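\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Q}{\mathbb{Q}} \newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}} \newcommand{\GG}{\mathbf{G}}
\newcommand{\cG}{\mathcal{G}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fg}{\mathfrak{g}} \newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}} \newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}} \newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\ad}{ad} \DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Arithmetic Monodromy Groups of Exceptional Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 22E40. Secondary: 14D05, 20G41}

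\begin{abstract}
For each of the types $G_2$, $F_4$, $E_6$, $E_7$, $E_8$, we construct a rigid local system on the thrice punctured projective line whose monodromy is an arithmetic group of that type. By a theorem of F\ae rgeman, these local systems are of geometric origin.
\end{abstract}

\maketitle

\section{Introduction}

Let $\GG$ be an absolutely simple algebraic group over a number field $K$, and let $\Gamma\subset\GG(O_K)$ be Zariski dense in the $\Q$-group $R_{K/\Q}\GG$. The group $\Gamma$ is {\bf arithmetic} if its index in $\GG(O_K)$ is finite, and {\it thin} otherwise \cite{Sar}. By the type of $\Gamma$ we mean the Cartan--Killing type of $\GG$.

Geometry supplies many such groups. Given a smooth projective family $f:X\to S$, the group $\pi_1(S)$ acts on each direct summand of $R^if_*\Q$, and we call the image a monodromy group. The question whether monodromy groups are arithmetic goes back to Griffiths and Schmid \cite{GS}. Some are thin \cite{DM}, \cite{BT}. Many are arithmetic, for example those of cyclic coverings of the line with many branch points \cite{V3} and many hypergeometric groups \cite{SV}. These arithmetic examples have classical type. Families of abelian varieties over Shimura varieties show that every classical type occurs.

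For the exceptional types, it is already difficult to realise the Zariski closure. Serre \cite[8.8]{Se} asked for motives of type $G_2$ and $E_8$. Local systems of geometric origin with Zariski dense monodromy were constructed for $G_2$ by Dettweiler and Reiter \cite{DR1}, and for $G_2$, $E_7$, $E_8$ by Yun \cite{Yun}. For $F_4$ they come from \cite{GLY} together with \cite{Fa}. The last case, $E_6$, was recently settled by Kr\"amer, Litt and Maculan \cite{KLM}. In each case the result concerns the Zariski closure. On the other hand, the tautological local systems on Shimura varieties of type $E_6$ and $E_7$ have arithmetic monodromy, but are not known to be of geometric origin (see \cite[\S1.2]{KLM}).

This leaves the integral form of the problem: {\it does each exceptional type occur as the type of an arithmetic monodromy group?} We know of no earlier example for any of the five types. We show that all five occur.

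Let $G$ be a connected reductive complex group. A homomorphism $\rho:\pi_1(\PP^1\setminus\{0,1,\infty\})\to G$ is {\it irreducible} if its image lies in no proper parabolic subgroup. It is {\it rigid} if, in addition, $H^1(\PP^1,j_*\fg^{der})=0$, where $j$ is the inclusion in $\PP^1$. We prove

\begin{theorem}\label{main}
Let $G$ be the adjoint complex group of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. There are a number field $K$, a $K$-form $\GG$ of $G$ of $K$-rank at least two, and a rigid homomorphism
\[\rho:\pi_1(\PP^1\setminus\{0,1,\infty\})\to\GG(O_K)\]
with quasi-unipotent local monodromies, whose image has finite index in $\GG(O_K)$.

The local monodromy at $1$ is a long root element. The local monodromy at $0$ has order $4$ for $G_2$, order $6$ for $F_4$, and order $5$ for $E_6,E_7,E_8$. For $E_7$ and for $E_8$, infinitely many fields $K$ occur.
\end{theorem}

The link with geometry is the main theorem of \cite{Fa}, which we state in the case we need.

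\begin{theorem}[F\ae rgeman]\label{faergeman}
Let $G$ be semisimple, and let $\rho$ be rigid with quasi-unipotent local monodromies. For each irreducible representation of $G$, there are a dense open set $S\subset\PP^1\setminus\{0,1,\infty\}$ and a smooth projective family $f:X\to S$ such that the associated local system on $S$ is a direct summand of some $R^if_*\C$.
\end{theorem}

\begin{corollary}\label{geometric}
For each exceptional type, there is a smooth projective family $f:X\to S$ over an open subset of $\PP^1$, and a direct summand of some $R^if_*\Q$, whose monodromy group is an arithmetic group of that type.
\end{corollary}

\begin{remark}
Theorem \ref{faergeman} is quoted from a preprint, whose first version refers to companion papers for some inputs from the geometric Langlands programme. We use it only to deduce Corollary \ref{geometric}. The proof of Theorem \ref{main} is independent of it.
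\end{remark}

\begin{remark}
Our local systems are analogues of the hypergeometric ones \cite{BH}, with a long root element in place of a transvection. For $G_2$, rigid triples containing a long root element appear in \cite{DR2}. The local data we use for $E_7$ correspond to a ``free-field fixture'' in the physics tables of \cite{CDTZ}, and we owe the choice of conjugacy classes to those tables. No result of these three papers is used.
\end{remark}

\subsection{Description of the Proof}

The monodromy group is generated by an element $A$ of finite order and a root element $e^N$. Put $N_j=\Ad(A^j)N$ and
\begin{equation}\label{invariants}
B=Ae^N,\qquad \kappa_j=(N_0,N_j),\qquad c=(N_0,[N_1,N_2]),
\end{equation}
where $(\,,)$ is the invariant form on the Lie algebra. In Section \ref{criterionsection} we show that a Zariski dense integral group of this shape is arithmetic if
\begin{equation}\label{conditions}
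\kappa_1=0,\qquad \kappa_2\in\Q,\qquad c\neq0 .
\end{equation}
The vanishing of $\kappa_1$ makes neighbouring root elements generate a unipotent group. From their commutators we obtain a lattice in the unipotent radical of a parabolic subgroup. The closest earlier criteria are those of \cite{V1} and \cite{SV}, which concern groups over $\Q$. Ours requires no knowledge of the field $K$.

We do not write $N$ down. In Sections \ref{familysection} and \ref{e8section} we construct families of rigid triples in which the eigenvalues of $B$ vary. Rigid local systems are integral \cite{KP}, and we deduce from this that each family is finite over its space of eigenvalues. The semisimple part of $B$ can therefore be prescribed. In Section \ref{tracesection} we express $\kappa_1,\kappa_2,c$ through characters evaluated at $B$ and $B^2$. In Section \ref{proofsection} we choose eigenvalues which force both (\ref{conditions}) and Zariski density.

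\tableofcontents

\section{Algebraic Groups}

\subsection{Unipotent generators}

The following theorem is due to Raghunathan \cite{Ra} and Venkataramana \cite{V2}. We use the formulation in \cite[\S2]{V3}.

\begin{theorem}\label{unipotent}
Let $\GG$ be absolutely almost simple over a number field $K$, of $K$-rank at least two. Let $U^{\pm}$ be the unipotent radicals of two opposite proper parabolic $K$-subgroups. A subgroup of $\GG(O_K)$ which meets both $U^{\pm}(O_K)$ in subgroups of finite index has finite index in $\GG(O_K)$.
\end{theorem}

\subsection{Root elements}\label{rootelements}

Let $\fg$ be an absolutely simple Lie algebra over a field $K$ of characteristic zero. We normalise the invariant form so that long roots have norm $2$. A {\it root element} of $\fg$ is an element which is conjugate over $\overline K$ to a long root vector. Over $\C$ the root elements form one orbit $\cO(\fg)$, of dimension $2h^\vee-2$, where $h^\vee$ is the dual Coxeter number. We recall some standard facts (see \cite{CSUW}).

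A root element $x$ satisfies
\begin{equation}\label{extremal}
[x,[x,y]]=-2(x,y)\,x\qquad(y\in\fg).
\end{equation}
Conversely, let $x\ne 0$ be an element of a complex semisimple Lie algebra $\fh$ with $[x,[x,\fh]]\subset\C x$. Then $x$ is a root element of a simple ideal of $\fh$.

The stabiliser of the line $Kx$ is a parabolic subalgebra, and we write $\fu_x$ for its nilradical. By the Bruhat decomposition, two root elements $x,y$ are root vectors for a common Cartan subalgebra over $\overline K$. Hence, if $(x,y)\neq0$, the two parabolic subalgebras are opposite. If $(x,y)=0$, then $x$ and $y$ generate an algebra of nilpotent elements, and $[x,y]$ lies in $\fu_x\cap\fu_y$ and commutes with $x$ and $y$.

A {\it triangle} is a triple $(x,y,z)$ of pairwise orthogonal root elements with $c=(x,[y,z])\neq0$. By \cite[\S5]{CSUW}, the algebra generated by three root elements is spanned by eight monomials, whose multiplication table depends only on the three inner products and on $c$. Hence a triangle generates a copy of $\mathfrak{sl}_3(K)$, in which
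\begin{equation}\label{triangle}
x=e_{12},\qquad y=e_{23},\qquad z=c\,e_{31}.
\end{equation}

\subsection{Rigidity}

Let $\fh$ be a complex simple Lie algebra and $N\in\cO(\fh)$. Suppose that $A$ and $B=Ae^N$ act on $\fh$ by automorphisms, with no common non-zero fixed vector. The Euler characteristic formula gives
\begin{equation}\label{scott}
\dim\cO(\fh)-\dim\fh^A-\dim\fh^B=\dim H^1(\PP^1,j_*\fh)\geq0 .
\end{equation}
This is Scott's inequality \cite{Sc}. The group $H^1$ is the tangent space to the moduli space of local systems with the given local monodromy classes. We also need \cite[Theorem 1.2]{KP}, in the following case.

\begin{theorem}[Klevdal--Patrikis]\label{integral}
Let $M$ be connected reductive, and let $\rho:\pi_1(\PP^1\setminus\{0,1,\infty\})\to M(\C)$ be rigid, with quasi-unipotent local monodromies and finite image in $M/[M,M]$. Then $\rho$ is conjugate to a homomorphism into $M(O_E)$, for some number field $E$.
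\end{theorem}

\begin{lemma}\label{poles}
Let $\varphi$ be a rational function on a torus over $\overline\Q$. Suppose that $\varphi$ takes algebraic integer values at all torsion points of a dense open set. Then $\varphi$ is regular.
\end{lemma}

\begin{proof}
Write $\varphi=g/h$, where $g,h$ are coprime Laurent polynomials whose coefficients are algebraic integers. If $\varphi$ is not regular, there is a $\overline\Q$-point $t$ with $h(t)=0$ and $g(t)\neq0$. Choose a place of $\overline\Q$, above a prime $p$, at which $g(t)$ and the coordinates of $t$ are units.

Some torsion point is congruent to $t$ at this place, and so are its translates by all points of $p$-power order. These translates are Zariski dense. At each of them $g$ is a unit and $h$ is not, contrary to the hypothesis.
\end{proof}

\section{A Criterion for Arithmeticity}\label{criterionsection}

\begin{notation}
In this section $\GG$ is an adjoint group of exceptional type over a number field $K$, with Lie algebra $\fg$ over $K$, and $\Gamma\subset\GG(O_K)$. Let $\cN$ be the set of nilpotent $n\in\fg$ such that $e^{kn}\in\Gamma$ for some integer $k\geq1$. For a root element $x$, put $\fn(x)=\cN\cap\fu_x$.
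\end{notation}

The set $\cN$ is stable under $\Gamma$. By Malcev's theory of subgroups of unipotent $\Q$-groups, it has the following property.
\begin{itemize}
\item[(M)] If a subalgebra of $\fg$ consists of nilpotent elements, then its intersection with $\cN$ is a Lie algebra over $\Q$.
\end{itemize}

\begin{lemma}\label{graded}
Let $(x,y,z)$ be a triangle contained in $\cN$. There is a $\Q$-subalgebra $\fh=\fh(x,y,z)$ of $\fg$ with the following properties, where $v,v'$ are any two distinct members of the triangle.

{\rm [1]} $\fh\cap\fu_v=\fn(v)$.

{\rm [2]} $\fh$ is generated over $\Q$ by $x,y,z$ and $\fn(v)$.

{\rm [3]} $\fh$ is generated over $\Q$ by $\fn(v)$ and $\fn(v')$.
\end{lemma}

\begin{proof}
We use the coordinates (\ref{triangle}).

{\it Step 1. Every $e_{ij}$ with $i\neq j$ lies in $\cN$, and in the $\Q$-algebra generated by $x,y,z$.} Fix either of these two sets, and let $I_{ij}$ consist of those $t\in K$ for which $te_{ij}$ belongs to it. The $I_{ij}$ are $\Q$-subspaces, and $I_{ik}I_{kj}\subset I_{ij}$ for distinct $i,j,k$. So $1\in I_{ij}$ and $c\in I_{ji}$ whenever $i<j$. It follows that $cI_{ij}\subset I_{ik}I_{ki}I_{ij}\subset I_{ij}$ for all $i\ne j$. Since $c$ is algebraic, every $I_{ij}$ contains $\Q(c)$.

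{\it Step 2. Construction of $\fh$.} Consider the weights on $\fg$ of the diagonal subalgebra of $\mathfrak{sl}_3$. The coroot of a root element has eigenvalues $0,\pm1,\pm2$, and $\pm2$ are simple. So the non-zero weights lie in
\[\Psi=\{\varepsilon_i-\varepsilon_j\}\cup\{\pm\varepsilon_i\},\]
a root system of type $G_2$. Put $\fn_\lambda=\cN\cap\fg_\lambda$ for $\lambda\ne0$. Weight spaces belonging to an open half plane generate an algebra of nilpotent elements. By (M), each $\fn_\lambda$ is a $\Q$-space, and
\begin{equation}\label{bracket}
[\fn_\lambda,\fn_\mu]\subset\fn_{\lambda+\mu}\qquad(\lambda+\mu\neq0).
\end{equation}
If $\beta\in\Psi$ is long and $\langle\mu,\beta^\vee\rangle=1$, then $\ad e_\beta:\fg_{\mu-\beta}\to\fg_\mu$ is bijective, with inverse $\ad e_{-\beta}$. Therefore
\begin{equation}\label{move}
[e_\beta,\fn_{\mu-\beta}]=\fn_\mu .
\end{equation}
Put $\fh=\sum_\lambda\fn_\lambda+\sum_\lambda[\fn_\lambda,\fn_{-\lambda}]$.

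To see that $\fh$ is a subalgebra, we argue as for root graded Lie algebras \cite{BM}. It suffices to show that each $d\in[\fn_\lambda,\fn_{-\lambda}]$ normalises each $\fn_\mu$. For $\mu\neq\pm\lambda$ this follows from (\ref{bracket}) and the Jacobi identity. For $\mu=\pm\lambda$ it then follows from (\ref{move}), because neither $\beta$ nor $\mu-\beta$ equals $\pm\lambda$.

{\it Step 3. The space $\fn(e_{ij})$ is a sum of spaces $\fn_\lambda$.} By symmetry, we may consider $e_{13}$. Write $n\in\fn(e_{13})$ as
\[n=n_{13}+n_{12}+n_{23}+n_1+n_{-3},\]
according to the weights $\varepsilon_1-\varepsilon_3$, $\varepsilon_1-\varepsilon_2$, $\varepsilon_2-\varepsilon_3$, $\varepsilon_1$, $-\varepsilon_3$. By (M), $[e_{12},n]=[e_{12},n_{23}]$ lies in $\cN$. So $n_{23}\in\cN$ by (\ref{move}), and similarly $n_{12}\in\cN$. After subtracting these two terms we may assume that they vanish.

The weights of $n$ and $e_{21}$ are now positive on ${\rm diag}(1,2,-3)$. The weights of $[e_{21},n]$ and $e_{12}$ are positive on ${\rm diag}(2,1,-3)$. Applying (M) twice, we find that $[e_{12},[e_{21},n]]=n_{13}+n_1$ lies in $\cN$. Hence $n_{-3}\in\cN$. The same argument with $e_{32}$ and $e_{23}$ gives $n_1\in\cN$, and so $n_{13}\in\cN$ too.

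Step 3 proves [1]. The weights of $\fu_v$ include a long root, some $\varepsilon_i$, and some $-\varepsilon_j$. So, by (\ref{move}), $\fn(v)$ and the $e_{ij}$ generate $\fh$. With Step 1 this gives [2]. Finally, $\fn(v)\cup\fn(v')$ contains five of the six elements $e_{ij}$, and these generate the sixth. This gives [3].
\end{proof}

\begin{proposition}\label{criterion}
Suppose that $\Gamma$ is Zariski dense in $\GG$, and that the traces of $\Ad\Gamma$ generate the field $K$. Suppose that $\Gamma$ is generated by $A$ and $e^N$, where $N$ is a root element, and that {\rm (\ref{conditions})} holds. Then $\GG$ has $K$-rank at least two, and $\Gamma$ has finite index in $\GG(O_K)$.
\end{proposition}

\begin{proof}
First, $\fg$ is irreducible as a $\Q[\Gamma]$-module. Indeed, $\fg\otimes_\Q\C$ is a sum of irreducible modules indexed by the embeddings of $K$. They have different characters and are permuted transitively by ${\rm Aut}(\C)$.

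Put $Z_0=[N_0,N_1]$, $Z_1=[N_1,N_2]$ and $q=\kappa_2/c\in\Q(c)$. Since $\kappa_1=0$, the elements
\[N_2-qZ_1=e^{-q\ad N_1}N_2,\qquad N_0-qZ_0=e^{q\ad N_1}N_0\]
are root elements. By the choice of $q$, both
\[\Delta=(N_0,\,N_1,\,N_2-qZ_1)\quad\text{and}\quad\Delta'=(N_0-qZ_0,\,N_1,\,N_2)\]
are triangles. In particular the $K$-rank is at least two. Computing in $\Delta$ with (\ref{triangle}), we get $[Z_1,Z_0]=cN_1$.

We claim that both triangles lie in $\cN$. By (M), $Z_0\in\fn(N_1)$. If $t\in K$ and $tN_1\in\cN$, then (M) gives $tZ_1=[tN_1,N_2]\in\fn(N_1)$, and then $tcN_1=[tZ_1,Z_0]\in\cN$. Thus $\Q(c)N_1\subset\cN$. It follows that $qZ_0$ and $qZ_1$ lie in $\fn(N_1)$, and the claim follows.

The members of $\Delta$ and $\Delta'$ differ by elements of $\fn(N_1)$. By part [2] of Lemma \ref{graded}, $\fh(\Delta)=\fh(\Delta')$. By part [3], the first algebra is generated by $\fn(N_0)$ and $\fn(N_1)$, and the second by $\fn(N_1)$ and $\fn(N_2)$. Hence $\fh(\Delta)$ is stable under $A$. It contains $N_0$, so it is also stable under $e^N$. By irreducibility $\fh(\Delta)=\fg$, and part [1] gives $\fu_N\subset\cN$.

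Thus $\Gamma$ meets $U(O_K)$ in a subgroup of finite index, where $U=\exp\fu_N$. Choose $\gamma\in\Gamma$ with $(N,\Ad(\gamma)N)\neq0$, and apply Theorem \ref{unipotent} to $U$ and $\gamma U\gamma^{-1}$.
\end{proof}

\section{Families of Rigid Local Systems}\label{familysection}

\subsection{The element $A$}

\begin{notation}
Let $\cG$ be the complex group $G_2$, $F_4$ or $E_8$, with Lie algebra $\fg$ and maximal torus $T$. Simple roots are numbered as in Bourbaki, and a root $\sum n_i\alpha_i$ is written $n_1n_2\cdots$. Put $\zeta=e^{2\pi i/5}$, $z=e^{2\pi i/6}$ and $\omega=z^2$. Define $A\in T$ by the values of the simple roots on it:
\[G_2:\ (i,i),\qquad F_4:\ (\omega,\omega,z,z),\qquad E_8:\ (\zeta,\dots,\zeta).\]
\end{notation}

We use the chain of standard Levi subgroups $M$ obtained by adding the simple roots one at a time. The order is $2,1$ for $G_2$; it is $1,2,3,4$ for $F_4$; and it is $1,3,4,2,5,6,7,8$ for $E_8$. Let $M'$ be the derived group of $M$ and $\fm$ its Lie algebra. Let $L$ be the centraliser of $A$ in $M'$. It is connected, because $M'$ is simply connected. Counting the roots which equal $1$ on $A$ gives the following table.
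\[\begin{array}{c|cc|cccc|cccccccc}
M'&A_1&G_2&A_1&A_2&B_3&F_4&A_1&A_2&A_3&A_4&D_5&E_6&E_7&E_8\\ \hline
\dim\cO(\fm)&2&6&2&4&8&16&2&4&6&8&14&22&34&58\\
\dim L&1&4&1&2&5&12&1&2&3&4&9&16&27&48
\end{array}\]
Put $\delta(M)=\dim\cO(\fm)-\dim L$. Then $\delta(M)$ is the rank of $M'$, except that $\delta(E_8)=10$.

For $N\in\overline{\cO(\fm)}=\cO(\fm)\cup\{0\}$, put $B_N=Ae^N$ and $\Gamma_N=\langle A,e^N\rangle$. The semisimple part of $B_N$ is conjugate in $M$ to a point of
\[D_M=A\cdot(T\cap M').\]
We call $N$ {\it reductive} if the Zariski closure of $\Gamma_N$ is reductive. We call $N$ {\it irreducible} (for $M$) if $\Gamma_N$ lies in no proper parabolic subgroup of $M$. By \cite{Ri}, $N$ is reductive if and only if its $L$-orbit is closed. It is irreducible if and only if, in addition, its stabiliser in $L$ is finite. Irreducibility is an open condition.

\subsection{Prescribing the eigenvalues}

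\begin{proposition}\label{onto}
Let $Y\subset\overline{\cO(\fm)}$ be a closed, irreducible, $L$-stable subvariety defined over $\overline\Q$, which contains an irreducible element. Let $D\subset T$ be a torsion translate of a subtorus, with $\dim D=\dim Y-\dim L$. Assume that, for all $N\in Y$, we have $\dim\fm^{B_N}\geq\delta(M)$, and that the semisimple part of $B_N$ is $M$-conjugate into $D$. Then

{\rm [1]} Every irreducible $N\in Y$ defines a rigid local system.

{\rm [2]} Every $b\in D$ is $M$-conjugate to the semisimple part of $B_N$, for some reductive $N\in Y$.
\end{proposition}

\begin{proof}
Part [1] is immediate from (\ref{scott}).

Let $X=Y/\!/L$, an irreducible affine variety of dimension $\dim D$. Let $\overline D$ be the image of $D$ in $M/\!/M$, so that $D\to\overline D$ is finite. The class of $B_N$ defines a morphism $\pi:X\to\overline D$. Only finitely many conjugacy classes have a given semisimple part. So, by [1], $\pi$ has finite fibres on the dense open set of irreducible points. Hence, over a dense open subset of $\overline D$, the map $\pi$ is a finite \'etale covering whose fibres consist of irreducible points.

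Let $\varphi\in\overline\Q[X]$ be the trace, in a faithful representation of $M$, of a word in $A$ and $e^N$. Consider the characteristic polynomial of $\varphi$ over $\overline\Q(\overline D)$. At a general torsion point of $D$, its coefficients are, up to sign, the elementary symmetric functions of the values of $\varphi$ on the fibre. By [1] and Theorem \ref{integral}, these are algebraic integers. By Lemma \ref{poles}, the coefficients are regular on $D$. Therefore $\varphi$ is integral over $\C[\overline D]$.

The variety $X$ is closed in $(M\times M)/\!/M$. By \cite{Vi2}, the coordinate ring of the latter is integral over the subring generated by traces of words. So $\pi$ is finite, and hence surjective. Every point of $X$ comes from a closed orbit, which proves [2].
\end{proof}

\subsection{Existence of irreducible elements}\label{slice}

Let $M_0\subset M$ be consecutive members of a chain. Then $M_0$ is the centraliser in $M$ of a one dimensional torus $S\subset M'$. Suppose that $N\in\cO(\fm_0)$ is irreducible for $M_0$, and that its stabiliser in $L$ has identity component $S$. The orbit $LN$ is closed.

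Let $Y\subset\overline{\cO(\fm)}$ be closed, $L$-stable, and smooth at $N$. Luna's slice theorem \cite{Lu} gives the following.
\begin{itemize}
\item[(S)] If $S$ has both a positive and a negative weight on $T_NY/T_N(LN)$, then $Y$ contains elements which are irreducible for $M$.
\end{itemize}
Indeed, a general point of the slice then has a closed orbit and a finite stabiliser.

The space $T_N\cO(\fm)$ has an $S$-invariant symplectic form, and its zero weight space is $T_N\cO(\fm_0)$. The weights of $S$ on ${\rm Lie}(L)$ are also symmetric, and their zero weight space has dimension $1+\dim\fm_0^A$. Hence the non-zero weights on $T_N\cO(\fm)/T_N(LN)$ are symmetric about $0$, and their number is
\begin{equation}\label{count}
\delta(M)-\delta(M_0)+1 .
\end{equation}

\begin{proposition}\label{family}
If $M\neq E_8$, then the hypotheses of Proposition \ref{onto} hold with $Y=\overline{\cO(\fm)}$ and $D=D_M$.
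\end{proposition}

\begin{proof}
Since $\delta(M)$ is the rank of $M'$, we need only find an irreducible element. If $M'=SL_2$, then $A$ normalises exactly two Borel subalgebras, and any $N$ outside them will do.

We continue by induction along the chain. By Proposition \ref{onto} for $M_0$, a general $N\in\cO(\fm_0)$ is irreducible for $M_0$, and the semisimple part of $B_N$ is conjugate to a general point of $D_{M_0}$. A root of $M$ which is constant on $D_{M_0}$ is orthogonal to the roots of $M_0$. The only such roots are $\pm21$ in $G_2$ and $\pm1232$ in $F_4$, and they are not $1$ on $A$.

So $B_N$ is regular semisimple in $M$, and its connected centraliser lies in $M_0$. The stabiliser of $N$ in $L$ therefore has identity component $S$. The number (\ref{count}) is $2$, and (S) applies.
\end{proof}

\section{The Group $E_8$}\label{e8section}

In this section $\cG=E_8$. The centraliser of $A$ has dimension $48$ and type $A_4+A_4$. There is only one class of elements of order five with this centraliser, so $A$ is conjugate to its non-trivial powers. Let $\theta$ be the highest root. Then $\theta(A)=\zeta^{-1}$. The coset $D_{E_7}$ is defined by $\theta(t)=\theta(A)$, and $D_{E_6}$ by this equation together with $\alpha_8(t)=\alpha_8(A)$.

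\subsection{The Zariski closure}

Let $N\in\overline{\cO(\fg)}$ be reductive. Let $H$ be the Zariski closure of the group generated by $e^{N_0},\dots,e^{N_4}$, and let $R$ be the connected centraliser of $H$. Since $B_N^5\in H$, the group $R$ centralises the semisimple part of $B_N^5$.

\begin{lemma}\label{closure}
{\rm [1]} Either $R$ contains a subgroup of type $A_3$ or $G_2$, or the pair $(H,R)$ has type $(E_6,A_2)$, $(E_7,A_1)$ or $(E_8,1)$.

{\rm [2]} If $H$ has type $E_6$ or $E_7$, then $A$ centralises no root $SL_2$ of $R$.
\end{lemma}

\begin{proof}
[1] We may assume that $N\neq0$. The group $H$ is normal in a reductive group and is generated by unipotent elements, so it is connected and semisimple. Each $N_j$ is a root element of a simple ideal of $\fh={\rm Lie}(H)$. Thus $A$ permutes these ideals transitively. There cannot be five of them, because one element does not generate a simple Lie algebra. So $H$ is simple, and it has Dynkin index one in $E_8$.

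If $H$ is classical, the images of the five $N_j$ span its natural module. This module therefore has dimension at most $5$ in types $A$ and $C$, and at most $10$ in types $B$ and $D$. A simple subgroup of index one is a subsystem subgroup, or the fixed group of a graph automorphism of one (\cite{Dy}, \cite[\S2]{LS1}). In $E_8$, those of types $A_1,\dots,A_4$, $B_2,B_3,B_4$, $D_4,D_5$ and $G_2$ lie in a subsystem subgroup $D_5$, which is centralised by $A_3$. The connected centralisers of $F_4$, $E_6$ and $E_7$ are $G_2$, $A_2$ and $A_1$.

[2] Having order five, $A$ acts on $H$ and on $R$ by inner automorphisms. So it lies in the maximal rank subgroup $HR$. Suppose that [2] fails. Then we can choose a maximal torus of $HR$ containing $A$, and a root $\beta$ of $R$ with $\beta(A)=1$. We count the roots of $H$ which lie in the root system $A_4+A_4$ of the centraliser of $A$.

If $H=E_7$, these are the roots orthogonal to $\beta$, and they form $A_2+A_4$. So $\dim\fh^A=33$. Since $33+7>34$, this contradicts (\ref{scott}).

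If $H=E_6$, take a root $\gamma$ of $R$ with $(\beta,\gamma)=1$. We count the roots of $A_4+A_4$ orthogonal to $\beta$ and $\gamma$. If $\gamma(A)=1$, there are at least $20$. Otherwise $\gamma$ projects to minuscule weights of norms $4/5$ and $6/5$ in the two factors. The roots orthogonal to $\gamma$ then form $A_3+(A_2+A_1)$. Those also orthogonal to $\beta$ form $A_2+(A_2+A_1)$ or $A_3+A_1$, with $14$ roots in either case. So $\dim\fh^A\geq20$. Since $20+6>22$, this again contradicts (\ref{scott}).
\end{proof}

\subsection{A family with $B$ subregular}

\begin{proposition}\label{e8family}
For $M=E_8$ and $D=\ker\alpha_8$, there is a variety $Y$ which satisfies the hypotheses of Proposition \ref{onto}.
\end{proposition}

\begin{proof}
Let $b$ be a general point of $D_{E_7}\cap\ker\alpha_8$. The roots which are $1$ on $b^5$ form the system $A_2$ spanned by $\theta$ and $\alpha_8$. Only $\pm\alpha_8$ are $1$ on $b$. In particular $b$ is regular in the Levi subgroup of type $E_7$. By Proposition \ref{family}, there is a reductive $N\in\mathfrak e_7$ such that $B=B_N$ is conjugate to $b$ in that Levi subgroup.

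By Lemma \ref{closure} [1], $H$ has type $E_6$ or $E_7$. In the first case $R$ is the derived group of the centraliser of $B^5$. So $R$ contains the root $SL_2$ which centralises $B$. This $SL_2$ commutes with $A=Be^{-N}$, contrary to Lemma \ref{closure} [2]. Thus $H=E_7$. As $\theta(A)\neq1$, the fixed space of $\Gamma_N$ in $\fg$ is $\C\theta^\vee$. We are therefore in the situation of \ref{slice}, with $S=\theta^\vee(\C^*)$.

Let $Z\subset E_8$ be the set of semisimple elements with ten dimensional centraliser, and put $\fr=[\fg^B,\fg^B]\simeq\mathfrak{sl}_2$. Near $B$, the set $Z$ is swept out by the conjugates of the centre of the centraliser of $B$. So $Z$ is smooth of codimension three at $B$, and its tangent space, translated on the left to $1$, is $\fr^\perp$.

The differential at $N$ of the map $\cO(\fg)\to E_8$, $N'\mapsto B_{N'}$, has image $(\fg^{N})^\perp$ after the same translation. Now $\fr\cap\fg^N=\fr\cap\C\theta^\vee=0$. Hence this map is transverse to $Z$ at $N$.

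Let $Y$ be the closure of the component through $N$ of the preimage of $Z$. It is $L$-stable, defined over $\overline\Q$, and smooth at $N$. Its dimension is $55=\dim L+\dim D$. For $N'\in Y$ we have $\dim\fg^{B_{N'}}\geq10$, and the semisimple part of $B_{N'}$ is conjugate into $D$, because both conditions are closed.

The normal space to $Y$ in $\cO(\fg)$ at $N$ is isomorphic to $\fr$, on which $S$ has weights $-1,0,1$. The number (\ref{count}) is $10-7+1=4$. So $S$ has a pair of opposite non-zero weights on $T_NY/T_N(LN)$. By (S), $Y$ contains an irreducible element.
\end{proof}

\section{Computation of Traces}\label{tracesection}

Let $N\in\cO(\fg)$ and $B=B_N$, and define $\kappa_j$ and $c$ by (\ref{invariants}). We have $\kappa_0=0$ and $\kappa_{-j}=\kappa_j$. Write $\chi_W$ for the character of a module $W$. For $G_2$ and $F_4$, let $V$ be the irreducible module of dimension $7$ and $26$ respectively. Its non-zero weights are the short roots, so $N^2=0$ on $V$. By (\ref{extremal}), $(\ad N)^3=0$ and
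\begin{equation}\label{kappa}
\tfrac12\tr_{\fg}(A^jN^2)=-\kappa_j .
\end{equation}

\begin{lemma}\label{hessian}
Let $a\in\cG$ have finite order, and suppose that $\fg^a$ is semisimple. Let $W$ be a module. For $X\in\fg$, let $X_i$ be the projections of $X$ to the simple ideals of $\fg^a$. Then $\tr_W(aX)=0$, and
\[Q_W(X):=\tfrac12\tr_W(aX^2)=\sum_i\lambda_i\,(X_i,X_i),\qquad\lambda_i=\frac{\tr_W(ah_i^2)}{2(h_i,h_i)},\]
where $h_i$ is any coroot of the $i$-th ideal.
\end{lemma}

\begin{proof}
The form $\tr_W(aX)$ is invariant under the centraliser of $a$, so it vanishes. Hence the bilinear form $\tr_W(aXY)$ is symmetric. By cyclicity of the trace, it is unchanged when $Y$ is replaced by $\Ad(a^{-1})Y$. It therefore factors through an invariant form on $\fg^a$.
\end{proof}

\begin{lemma}\label{first}
Put $\psi=\chi_{\fg}+2\chi_V$ for $G_2$, $\psi=\chi_{\fg}-\chi_V$ for $F_4$, and $\psi=\chi_{\fg}$ for $E_8$. Then $\psi(A)=0,-1,-2$ respectively, and
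\[\kappa_1=\psi(A)-\psi(B).\]
\end{lemma}

\begin{proof}
Let $m_\beta$ be the multiplicity of the root $\beta$ in $\psi$. Expand $e^N$. By (\ref{kappa}), it suffices to show that the linear term vanishes, that is, $\sum_\beta m_\beta\,\beta(A)\,\beta=0$.

For $E_8$ this follows from Lemma \ref{hessian}. The eigenspaces of $A$ on $\fg$ have dimensions $48,50,50,50,50$, so $\psi(A)=-2$.

For $G_2$, the short roots $10,11,21$ have $m_\beta=3$ and values $i,-1,-i$. The long roots $01,31,32$ have $m_\beta=1$ and values $i,1,i$. With their negatives, they contribute $-6i(\alpha_1+\alpha_2)$ and $6i(\alpha_1+\alpha_2)$.

For $F_4$, only long roots occur. The positive long roots with value $\omega$ are $1000$, $0100$, $1220$, $1122$, $1342$. Those with value $\omega^2$ are $1100$, $0120$, $1222$, $2342$. Each list has sum $4\alpha_1+7\alpha_2+8\alpha_3+4\alpha_4$. The other three positive long roots have value $1$.

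The values of $\psi(A)$ for $G_2$ and $F_4$ follow from the same lists.
\end{proof}

\begin{lemma}\label{second}
Assume that $\kappa_1=0$. Then
\[\begin{array}{lll}
G_2:&\chi_V(B^2)=-1-\tfrac13\kappa_2,\quad&\chi_{\fg}(B^2)=-2-\tfrac43\kappa_2-2c,\\[2pt]
F_4:&\chi_V(B^2)=-1-\kappa_2,&\chi_{\fg}(B^2)=-2-\kappa_2-2c,\\[2pt]
E_8:&\chi_{3875}(B)=\chi_{3875}(A)-\kappa_2,\quad&\chi_{\fg}(B^2)=-2-4\kappa_2-2c.
\end{array}\]
\end{lemma}

\begin{proof}
Take $a=A^2$. Then $\fg^a$ has type $A_1+\tilde A_1$, $A_2+\tilde A_2$ or $A_4+A_4$, where a tilde denotes short roots. So Lemma \ref{hessian} applies. We have $\chi_{\fg}(a)=-2$ and $\chi_V(a)=-1$. Let $N^{\pm}$ be the components of $N$ in the $\pm1$ eigenspaces of $A$.

We expand the trace of $B^2=a\,e^{N_{-1}}e^{N_0}$. The linear term vanishes. The projection of $N_{-1}+N_0$ to $\fg^a$ is $2N^+$, so the quadratic term is
\[Q_W(N_{-1}+N_0)=4Q_W(N^+)=4Q_W(N)-4Q_W(N^-).\]
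On $V$ we have $Q_V(N)=0$, and there are no higher terms. On $\fg$ we have $Q_{\fg}(N)=-\kappa_2$. By (\ref{extremal}), the two cubic terms are the traces of
\[Y\mapsto-(N_{-1},[N_0,Y])\,N_1\quad\text{and}\quad Y\mapsto-(N_0,Y)\,[N_1,N_2].\]
Each equals $-c$. The quartic term is $\kappa_1^2=0$. Thus
\begin{align*}
\chi_V(B^2)&=-1-4Q_V(N^-),\\
\chi_{\fg}(B^2)&=-2-4\kappa_2-4Q_{\fg}(N^-)-2c .
\end{align*}
For $E_8$ we have $N^-=0$. For $G_2$ and $F_4$, the element $N^-$ lies in the short root ideal of $\fg^a$, and $(N^-,N^-)=\frac1m\sum_{j=0}^{m-1}(-1)^j\kappa_j$, where $m$ is the order of $A$. Let $h$ be a coroot of that ideal.

{\it The case $G_2$.} Under $\fg^a$ we have $V=(1,3)+(2,2)$ and $\fg=\fg^a+(2,4)$. The values of $\tr(ah^2)$ are $4$ and $-32$, and $(h,h)=6$. The coefficients $\lambda$ are therefore $1/3$ and $-8/3$. Since $(N^-,N^-)=\kappa_2/4$, we get the stated formulae.

{\it The case $F_4$.} Here $V=(1,8)+(3,3)+(\bar3,\bar3)$ and $\fg=\fg^a+(3,\bar6)+(\bar3,6)$. The values of $\tr(ah^2)$ are $6$ and $-18$, and $(h,h)=4$. The coefficients $\lambda$ are therefore $3/4$ and $-9/4$. Since $(N^-,N^-)=(2\kappa_2-\kappa_3)/6$, it remains to show that $\kappa_3=0$.

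The centraliser of $A^3$ has type $B_4$, and $V=1+9+16$ under it. For a long coroot $h'$ we get $\tr_V(A^3h'^2)=4-8\neq0$. Since $N^2=0$ on $V$, Lemma \ref{hessian} shows that the projection $N'$ of $N$ to this centraliser is isotropic. Hence $\kappa_3=2(N',N')-(N,N)=0$.

{\it The case $E_8$.} The weights of the module of dimension $3875$ have norm at most $4$, so $N^3=0$ on it. By Lemma \ref{hessian} and (\ref{kappa}), the three functions $\kappa_1$, $\kappa_2$ and $\chi_{3875}(B)-\chi_{3875}(A)$ on $\cO(\fg)$ lie in the span of the two functions $(X_i,X_i)$. We find the relation among them by evaluating on $N$ in the $\mathfrak{sl}_2$ of $\theta$, without assuming $\kappa_1=0$.

Put $y=\zeta+\zeta^{-1}$. For such $N$ we have $\kappa_2=(y+2)\kappa_1$, and $\kappa_1\neq0$ in general. Under $SL_2\times E_7$, the only summand of $3875$ not killed by $N^2$ is $(3,133)$. Counting the roots of $E_7$ by height modulo five gives
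\[\tr_{\mathfrak e_7}(A)=27+27y+26(-1-y)=1+y.\]
So the third function equals $-(1+y)\kappa_1=\kappa_1-\kappa_2$ on this $\mathfrak{sl}_2$. As $A$ is conjugate to $A^2$, the same holds on a second root $\mathfrak{sl}_2$, with $y$ replaced by its Galois conjugate. These two evaluations show that $\kappa_1$ and $\kappa_2$ are independent, and that $\chi_{3875}(B)-\chi_{3875}(A)=\kappa_1-\kappa_2$ on all of $\cO(\fg)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofsection}

\begin{proposition}\label{examples}
Let $M'$ be of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. There is $N\in\cO(\fm)$ such that the Zariski closure of $\Gamma_N$ contains $M'$, the local system is rigid, $B_N$ is quasi-unipotent, and {\rm (\ref{conditions})} holds.
\end{proposition}

In each case we choose an element $b\in T$ of finite order. Propositions \ref{onto}, \ref{family} and \ref{e8family} then give a reductive $N$ for which the semisimple part of $B=B_N$ is conjugate to $b$. We check density and (\ref{conditions}). Rigidity follows from density, by Proposition \ref{onto} [1].

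\subsection{The groups $G_2$ and $F_4$}

For $G_2$, let both simple roots take the value $e^{2\pi i/7}$ on $b$. The short roots take each non-trivial seventh root of unity once, and so do the long roots. Hence $\chi_V$ and $\chi_{\fg}$ vanish at $b$ and at $b^2$. Lemmas \ref{first} and \ref{second} give
\[\kappa_1=0,\qquad\kappa_2=-3,\qquad c=1.\]

For $F_4$, use the usual coordinates, in which the long roots are $\pm e_j\pm e_k$ and the short roots are $\pm e_j$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. Put
\[b=\exp 2\pi i\,(\tfrac18,\tfrac38,\tfrac15,\tfrac25).\]
At a point $\exp2\pi i(t_j)$, put $x_j=2\cos2\pi t_j$. The sum of the values of the long roots is $\sum_{j<k}x_jx_k$. The sum of the values of the short roots is $\sum x_j+\prod2\cos\pi t_j$.

At $b$ the first sum is $-3$, so $\psi(b)=-1$. At $b^2$ the two sums are $-1$ and $1$, so $\chi_V(b^2)=3$ and $\chi_{\fg}(b^2)=4$. Therefore
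\[\kappa_1=0,\qquad\kappa_2=-4,\qquad c=-1.\]

We now prove density. For $F_4$, the values of long roots on $b$ have orders $2,4,5,40$, and the values of short roots have orders $5,8,20,40$. On $A$, long roots take cube roots of unity as values, and short roots take sixth roots of unity. So, for both groups, $b$ is regular, $B$ is conjugate to $b$, $N\ne 0$, and
\begin{itemize}
\item[(R)] no value of a root on $b$ is a value on $A$ of a root of the same length.
\end{itemize}

Suppose that $\Gamma_N$ fixes a non-zero vector of $\fg$. Since its closure is reductive, $\Gamma_N$ then lies in a proper Levi subgroup. The element $e^N$ lies in a simple factor $J$ of this Levi subgroup. Take a maximal torus $T_1$ of the Levi subgroup containing $A$. Then $B$ is conjugate to an element of $A\cdot(T_1\cap J)$. In $G_2$ and $F_4$, every proper connected subdiagram is orthogonal to some root; for $F_4$ it suffices to look at $B_3$ and $C_3$. Such a root is trivial on $T_1\cap J$, which contradicts (R). Hence $\Gamma_N$ has no fixed vector in $\fg$, and $N$ is irreducible.

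If $\Gamma_N$ is not Zariski dense, it therefore lies in a non-parabolic maximal subgroup $P$ of positive dimension. By \cite{Dy} and \cite{LS2}, the possibilities are
\begin{align*}
G_2:&\quad A_1,\ \ A_1\tilde A_1,\ \ A_2.2;\\
F_4:&\quad A_1,\ \ A_1G_2,\ \ A_1C_3,\ \ (A_2\tilde A_2).2,\ \ D_4.S_3,\ \ B_4 .
\end{align*}
The maximal $A_1$ is principal and contains no root element. If $P^\circ$ has two simple factors, then $N$ centralises one of them. The element $A$ normalises that factor and fixes a non-zero vector in its Lie algebra, which is impossible.

The group $\Gamma_N$ is generated by $e^N\in P^\circ$ and by $B$, whose order is $7$ for $G_2$ and $40$ for $F_4$. Also, each subgroup $D_4.2$ lies in a subgroup $B_4$. So we may replace $P$ by the connected group $A_2$ or $B_4$. With respect to a maximal torus containing $A$, this group contains all the long roots. On its Lie algebra, the left side of (\ref{scott}) is then at most $4-4-2$, respectively $12-10-4$. This contradiction proves density.

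\subsection{The groups $E_6$, $E_7$ and $E_8$}

For $u,v\in\C^*$, define $b(u,v)\in T\subset E_8$ by
\[(\alpha_1,\dots,\alpha_8)\longmapsto(\omega,\,-1,\,\omega,\,u,\,\omega,\,\omega,\,v,\,-1).\]

\begin{lemma}\label{coset}
Let $b=b(u,v)$. Then $\chi_{\fg}(b)=-2$ and $\chi_{3875}(b)\in\Q$. Moreover
\[\chi_{\fg}(b^2)=6+2\tau,\qquad\tau=u^6+u^{-6}+u^{12}v^6+u^{-12}v^{-6}.\]
\end{lemma}

\begin{proof}
Consider the Levi subgroup of type $2A_2+2A_1$ obtained by deleting $\alpha_4$ and $\alpha_7$. Inside it, $b$ is conjugate to an element of the normaliser of $T$ which lifts a Coxeter element $w$ of this Levi subgroup.

Let $\theta'$ be the highest root of $E_6$. The lattice fixed by $w$ is the orthogonal complement of $2A_2+2A_1$, so it has determinant $36$. It contains the orthogonal vectors $2\theta'-\alpha_2$ and $2\theta-\alpha_8$, both of norm $6$, and is therefore spanned by them. So $w$ fixes no non-zero weight of norm at most $4$. Each of the two character values at $b$ is thus the trace of $w$ on the zero weight space. This is an integer, and it is $-2$ for $\fg$.

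Similarly, $b^2$ is conjugate under $SL_3\times SL_3$ to a lift of $w^2$. The trace of $w^2$ on the Cartan subalgebra is $2$. The positive roots which it fixes are $\alpha_2,\theta',\theta'-\alpha_2$ and $\alpha_8,\theta,\theta-\alpha_8$, and their root spaces are centralised by $SL_3\times SL_3$. Since $\theta'(b)=u^3$ and $\theta(b)=-u^6v^3$, the formula follows.
\end{proof}

All character values at $A$ are rational. So, if the semisimple part of $B$ is conjugate to $b(u,v)$, Lemmas \ref{first}, \ref{second} and \ref{coset} give
\[\kappa_1=0,\qquad\kappa_2\in\Q,\qquad c+\tau\in\Q.\]
Thus (\ref{conditions}) holds whenever $\tau$ is irrational.

We always take $v^5=1$. The roots with $n_4=0$ form the system $A_1+A_2+A_4$. Among them, only $\pm\alpha_7$ are $1$ on $b(u,v)^5$.

{\it The cases $E_7$ and $E_8$.} Let $u$ have prime order $\ell\geq7$. The numbers $1,u^{\pm6},u^{\pm12}$ are linearly independent over $\Q(\zeta)$, so $\tau\notin\Q(\zeta)$. Every root has $|n_4|\leq6$, so $\pm\alpha_7$ are the only roots which are $1$ on $b(u,v)^5$. By Lemma \ref{closure} [1], the group $H$ will have type $E_7$ or $E_8$.

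For $E_7$, take $v=\zeta^{-1}$. A Weyl group element which sends $\alpha_7$ to $\theta$ moves $b(u,v)$ to a point $b\in D_{E_7}$. The corresponding $N$ lies in $\mathfrak e_7$, so $H=E_7$.

For $E_8$, take $v=1$, and let $b$ be a conjugate of $b(u,1)$ in $\ker\alpha_8$. Suppose that $H=E_7$. Then $R$ is the derived group of the centraliser of the semisimple part of $B^5$. Since $\alpha_7(b(u,1))=1$, the semisimple part of $B$ centralises $R$. Now $A$ acts on $R$ as $B$ does. This automorphism is both unipotent and of finite order, so it is trivial. This contradicts Lemma \ref{closure} [2]. Hence $H=E_8$.

{\it The case $E_6$.} Take $u=e^{2\pi i/8}\zeta^3$ and $v=\zeta$. Then $u^{12}v^6\in\Q(\zeta)$, whereas $u^6+u^{-6}=-i(\zeta^3-\zeta^{-3})\notin\Q(\zeta)$. So $\tau$ is irrational.

The root $\gamma=12343211$ has $(\gamma,\alpha_7)=-1$ and takes the value $\zeta^3$ on $b(u,v)$. The roots $\alpha_8$ and $\theta-\alpha_8$ also have inner product $-1$, and they take the values $\zeta$ and $\zeta^3$ on $A$. A Weyl group element which sends $(\alpha_7,\gamma)$ to $(\alpha_8,\theta-\alpha_8)$ therefore moves $b(u,v)$ to a point $b\in D_{E_6}$. The corresponding $N$ lies in $\mathfrak e_6$.

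A root which is $1$ on $b(u,v)^5$ has $n_4\in\{0,\pm4\}$. The fifteen roots with $n_4=4$ have $n_2=2$. They are obtained by choosing $n_1n_3$ from $12,13,23$, and $n_5n_6n_7n_8$ from $3210,3211,3221,3321,4321$. Such a root is $1$ on $b(u,v)^5$ exactly when $n_8=1$ and $3$ divides $n_1+n_3+n_5+n_6$. There are four of these.

So the centraliser of $b^5$ has only ten roots, and it contains no subgroup of type $A_3$ or $G_2$. By Lemma \ref{closure} [1], $H=E_6$. This completes the proof of Proposition \ref{examples}. \qed

\subsection{End of the proof}

Take $N$ as in Proposition \ref{examples}, and let $\Gamma$ be the image of $\Gamma_N$ in the adjoint group $G$ of $\fm$. The images of $A$, $e^N$ and $B^{-1}$ define a rigid homomorphism $\rho$ with the required local monodromies. Its image $\Gamma$ is Zariski dense.

By Theorem \ref{integral}, the traces of $\Gamma$ on $\fm$ are algebraic integers and generate a number field $K$. By \cite{Vi1}, there is a $K$-form $\GG$ of $G$ with $\Gamma\subset\GG(K)$. The action of $\Gamma$ on ${\rm Lie}(\GG)$ is absolutely irreducible and has integral traces, so it preserves an $O_K$-lattice. We use this lattice to define $\GG(O_K)$. The element $N=\log e^N$ is defined over $K$. By Proposition \ref{criterion}, $\GG$ has $K$-rank at least two and $\Gamma$ has finite index in $\GG(O_K)$.

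For $E_7$ and $E_8$, the field $K$ contains $c$, and hence contains $\tau\in\Q(\zeta,u)\setminus\Q(\zeta)$. So $K$ is ramified at $\ell$. As $\ell$ varies, we obtain infinitely many fields. \qed

\section{Connection with Monodromy}

We prove Corollary \ref{geometric}. Let $\rho$ be the homomorphism just constructed. Let $\mathbb V$ be the local system of $\Q$-vector spaces given by ${\rm Lie}(\GG)$. It is irreducible, by the first paragraph of the proof of Proposition \ref{criterion}.

The adjoint local system of $\rho$ is a direct summand of $\mathbb V\otimes\C$. By Theorem \ref{faergeman}, over a dense open set $S$ it is also a direct summand of some $R^if_*\C$, with $f$ smooth and projective. Hence there is a non-zero map $\mathbb V|_S\to R^if_*\Q$. It is injective, and its image is a direct summand by Deligne's semisimplicity theorem.

Finally, $\pi_1(S)$ maps onto $\pi_1(\PP^1\setminus\{0,1,\infty\})$. So the monodromy group of this summand is the image of $\rho$, which is arithmetic by Theorem \ref{main}. \qed

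\end{document}
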